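\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\oR}{\mathbb R}
\newcommand{\oS}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\uf}{\underline f}
\newcommand{\of}{\overline f}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sdp}{\operatorname{sdp}}
\newcommand{\Sep}{\operatorname{Sep}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}

\begin{document}

\title{The trade-off between size and accuracy of semidefinite relaxations\\ for polynomial minimization on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how large a semidefinite relaxation must be in order to approximate the minimum of a form of fixed degree $d\ge 3$ on the unit sphere in $\oR^n$. The relaxation is arbitrary, and need not come from any hierarchy.

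We prove that every relaxation with matrices of order at most $e^k$ misses the minimum of a typical Gaussian form by a factor of at least $(n/k)^{(d-2)/4}$, up to a factor logarithmic in $n/k$. The Lasserre hierarchy attains this trade-off up to logarithmic factors, so on such forms it is nearly optimal among all semidefinite relaxations. In particular, every constant approximation factor requires size $2^{\Omega(n)}$. We derive similar limits for measure-based upper bounds, for the cone of nonnegative forms, and for the set of separable quantum states.
\end{abstract}

\section{Introduction}\label{secintro}

Let $f$ be a form (a homogeneous polynomial) of degree $d$ in $n$ variables. We are concerned with approximating
\begin{equation}\label{eqfmin}
f_{\min}:=\min_{x\in\oS^{n-1}}f(x),\qquad \oS^{n-1}=\{x\in\oR^n:\|x\|=1\}.
\end{equation}
Errors are measured against the range $f_{\max}-f_{\min}$ of $f$ on the sphere. For $d=2$ this is an eigenvalue problem. For $d=3$ it already contains the maximum stable set problem, see \cite{dK08}. Throughout, $d\ge3$ is fixed, and $c,C$ denote positive constants that depend only on $d$ and may change from line to line.

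Write $\Sigma[x]_r$ for the sums of squares of polynomials of degree at most $r$, and let $\mu$ be a reference measure on the sphere. Lasserre \cite{Las01,Las11} introduced the bounds
\begin{align}
\uf^{(r)}&:=\sup\big\{\lambda: f-\lambda\in\Sigma[x]_r+(1-\|x\|^2)\oR[x]\big\},\label{eqlow}\\
\of^{(r)}&:=\inf\Big\{\int fs\,d\mu:\ s\in\Sigma[x]_r,\ \int s\,d\mu=1\Big\},\label{equp}
\end{align}
which satisfy $\uf^{(r)}\le f_{\min}\le\of^{(r)}$. Their behaviour as $r\to\infty$ is now well understood. Doherty and Wehner \cite{DW} proved the rate $O(1/r)$. De Klerk and Laurent \cite{dKL} showed that the upper bounds for the surface measure have worst-case rate $\Theta(1/r^2)$. Fang and Fawzi \cite{FF} obtained $O(1/r^2)$ for the lower bounds, and the rate $O(1/r^4)$ has recently been announced in \cite{B26}.

These results do not lead to efficient approximation when $n$ is large. For example, the relative error in \cite{FF} is $O((n/r)^2)$, once $r$ is of order $n$. At that level the matrices have order $\binom{n+r}{r}=2^{\Omega(n)}$. On the simplex, by contrast, fixed-degree problems admit a polynomial-time approximation scheme based on linear programming bounds \cite{dKLP}. Whether the sphere admits an approximation scheme is an old question, see \cite{dK08}. It is therefore natural to ask if the exponential size is a defect of these particular hierarchies, or if it is forced on every semidefinite approach.

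\medskip
We use the standard model of \cite{GPT,LRS}. A \emph{spectrahedron of size $R$} is the intersection $\mathcal F$ of the cone of positive semidefinite $R\times R$ matrices with an affine subspace. An affine image of $\mathcal F$ is a \emph{spectrahedral shadow of size $R$}. A \emph{semidefinite relaxation of size $R$} of problem \eqref{eqfmin} consists of such a set $\mathcal F$, a matrix $Y_x\in\mathcal F$ for each $x\in\oS^{n-1}$, and an affine function $\ell_f$ for each form $f$ of degree $d$, such that $\ell_f(Y_x)=f(x)$. It gives the bound
\[
\sdp(f):=\inf_{Y\in\mathcal F}\ell_f(Y)\ \le\ f_{\min}.
\]
The feasible region does not depend on $f$. Nothing else is assumed. The maps $x\mapsto Y_x$ and $f\mapsto\ell_f$ need not be continuous, symmetric or computable. The moment formulation of \eqref{eqlow} is a relaxation of size $\binom{n+r}r$.

The known negative results are of three kinds. First, particular hierarchies have large gaps on random forms. See \cite{BGL,H17,PR} for \eqref{eqlow}, and \cite{Gho} for a linear programming hierarchy. Second, there are results on general semidefinite programs that are exact or very accurate. Exact formulations do not exist in general \cite{Sch,Faw}, and Harrow, Natarajan and Wu \cite{HNW}, building on \cite{LRS}, proved a quasi-polynomial size bound for optimizing over separable states with inverse-polynomial error. Third, the exponential time hypothesis rules out constant-factor approximation of quartic forms in polynomial time \cite{B12}. To our knowledge, no superpolynomial size bound has appeared for general relaxations of \eqref{eqfmin} with a large constant approximation factor.

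\medskip
Our main result determines the whole trade-off between size and accuracy on random forms, up to logarithmic factors. A \emph{Gaussian form} is $f(x)=\ip{z}{x^{\otimes d}}$, where the tensor $z\in(\oR^n)^{\otimes d}$ has independent standard normal entries. With high probability such a form is bounded by $O(\sqrt n)$ on the sphere, see \eqref{eqrange} below. Set
\[
\Gamma(n,k):=\sqrt n\,\Big(\frac nk\Big)^{(d-2)/4}.
\]

\begin{theorem}\label{theomain}
Let $d\ge3$, let $n$ be large enough in terms of $d$, and let $f$ be a Gaussian form.
\begin{itemize}
\item[(i)] Let $\log n\le k\le n$. For every semidefinite relaxation of size at most $e^k$, with probability at least $1-e^{-cn}$,
\[
\sdp(f)\ \le\ -\,c\,\frac{\Gamma(n,k)}{\sqrt{\log(en/k)}}.
\]
\item[(ii)] Let $2d\le r\le n$. With probability at least $1-e^{-cn}$,
\[
\uf^{(r)}\ \ge\ -\,C\,\Gamma(n,r)\sqrt{\log(en/r)}.
\]
\end{itemize}
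\end{theorem}

The new statement is (i). Part (ii) is known up to logarithmic factors \cite{BGL,RRS}, and we include a short proof of the form stated here. Since $\log\binom{n+r}r\le r\log(2en/r)$, the two parts together show that, on Gaussian forms, no relaxation of the same size improves on $\uf^{(r)}$ by more than a power of $\log(en/r)$. For the worst case we obtain the following.

\begin{corollary}\label{corworst}
Let $\alpha\ge2$ and let $n$ be large enough in terms of $d$. If a relaxation of size $R$ satisfies $f_{\min}-\sdp(f)\le\alpha(f_{\max}-f_{\min})$ for all forms $f$ of degree $d$, then
\[
\max\{\log R,\log n\}\ \ge\ \frac{c\,n}{(\alpha^2\log\alpha)^{2/(d-2)}}.
\]
In particular, $R=2^{\Omega(n)}$ for every constant $\alpha$.
\end{corollary}

\begin{example}
For cubic and quartic forms, the relative error $\alpha$ of any relaxation is at least as large as shown in the following table, where $0<\delta<1$.
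\[
\begin{array}{|c||c|c|c|}
\hline
\text{size}& n^{O(1)} & \exp(n^\delta) & e^{o(n)}\\ \hline
d=3 & n^{1/4-o(1)} & n^{(1-\delta)/4-o(1)} & \text{unbounded}\\
d=4 & n^{1/2-o(1)} & n^{(1-\delta)/2-o(1)} & \text{unbounded}\\ \hline
\end{array}
\]
\end{example}

The proof of (i) has two steps. We draw $N$ Gaussian forms and consider their $2^N$ signed sums. The dual certificates for these sums define a positive semidefinite matrix-valued function on $\{\pm1\}^N$. We first show that, after smoothing, any such function has a square root whose Fourier coefficients decay exponentially beyond degree $\log R$. The certificates can thus be replaced by squares of low-degree polynomials in the signs. We then evaluate these squares at the signs that make all $N$ forms negative at a common random point. The squares stay nonnegative, while low-degree polynomials cannot tell these signs from uniform ones. This forces the certified bound to be poor.

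\bigskip\noindent
{\bf Organization of the paper.}
Section \ref{secpreli} recalls the approach of \cite{LRS} and the standard inequalities that we use. In Section \ref{secroot} we construct the square roots. We prove Theorem \ref{theomain}(i) and Corollary \ref{corworst} in Section \ref{seclower}, and Theorem \ref{theomain}(ii) in Section \ref{sectight}. Section \ref{secimpl} contains the applications.

\section{Preliminaries}\label{secpreli}

\subsection{The approach of Lee, Raghavendra \& Steurer}\label{secLRS}

Let $V$ be a finite-dimensional space of real functions on a set $K$, and let $\Sigma[V]$ be the cone of sums of squares of elements of $V$. For a function $f$ on $K$ put
\[
\uf^V:=\sup\{\lambda\in\oR: f-\lambda\in\Sigma[V]\}.
\]
This bound can only increase if we enlarge $V$, or if we restrict all functions to a subset of $K$. When $V$ consists of the polynomials of degree at most $r$ on the sphere, it equals $\uf^{(r)}$. The next lemma is standard \cite{GPT,LRS}. In it, the sphere may be replaced by any set $K$, and the forms by any linear space of functions on $K$.

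\begin{lemma}\label{lemV}
\begin{itemize}
\item[(a)] For every relaxation of size $R$ there is a space $V$ with $\dim V\le R^2+1$ such that $\sdp(f)\le\uf^V$ for all $f$.
\item[(b)] Every spectrahedral shadow of size $R$ that consists of nonnegative forms is contained in $\Sigma[V]$, for some $V$ with $\dim V\le R^2+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal F\neq\emptyset$ be the spectrahedron. The range of a matrix of maximum rank in $\mathcal F$ contains the range of every other matrix in $\mathcal F$. After restricting to this range, Slater's condition holds. By semidefinite duality, every affine function that is nonnegative on $\mathcal F$ therefore agrees on $\mathcal F$ with $Y\mapsto\gamma+\Tr(XY)$, for some $\gamma\ge0$ and $X\succeq0$. Note that $\Tr(XY)$ is the sum of the squares of the entries of $X^{1/2}Y^{1/2}$.

For (a), apply this to $\ell_f-\sdp(f)$ whenever $\sdp(f)$ is finite. Let $V$ be spanned by $1$ and the entries of $x\mapsto Y_x^{1/2}$. For (b), apply it to the affine function that sends $Y$ to the value at $x$ of the corresponding form. This gives $\gamma_x$ and $X_x$, and we let $V$ be spanned by $x\mapsto\sqrt{\gamma_x}$ and the entries of $x\mapsto X_x^{1/2}$.
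\end{proof}

Lee, Raghavendra and Steurer \cite{LRS} bound the size of relaxations on the Boolean cube by approximating positive semidefinite matrix-valued functions with squares of low-degree polynomials. We follow this strategy. Their approximation comes from entropy maximization, and its degree grows polynomially with the inverse of the error. They combine it with instances that involve only a few of the variables.

On the sphere, a form in few variables is tiny at most points. We therefore use forms in all the variables, and we need an exponentially small approximation error. For linear programs, a gain of this kind was obtained in \cite{KMR}. Ours comes from a two-point inequality for Schatten norms and an induction over the coordinates, a scheme familiar from matrix hypercontractivity \cite{BCL,BRW}. From memory, and without having been able to check it, we also mention a 2026 OpenAI preprint on semidefinite lifts of the matching polytope. We believe that it too treats matrix square roots one coordinate at a time, and we claim no priority for that idea.

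\subsection{Inequalities on the cube and in Gaussian space}\label{sectools}

For matrices, $\|\cdot\|$ is the Frobenius norm and $\|\cdot\|_{\rm op}$ is the operator norm. A function $F$ from $\{\pm1\}^N$ to a Euclidean space has a unique expansion $F(t)=\sum_{S\subseteq[N]}F_St^S$, where $t^S=\prod_{i\in S}t_i$. We use this expansion to define the degree of $F$ and to extend $F$ to $\oR^N$. We write $\|F\|_p=(\E_t\|F(t)\|^p)^{1/p}$, with $t$ uniform in $\{\pm1\}^N$. Then $\|F\|_2^2=\sum_S\|F_S\|^2$. Bonami's inequality \cite[Chapter 9]{OD} states that
\begin{equation}\label{eqbonami}
\|F\|_4\le3^{\deg (F)/2}\,\|F\|_2 .
\end{equation}
(The vector-valued case follows from the scalar case by Minkowski's inequality.) For independent uniform $x,y\in\{\pm n^{-1/2}\}^n$, Khintchine's inequality gives
\begin{equation}\label{eqkh}
\E|\ip xy|^s\le(s/n)^{s/2}\qquad(s\ge2).
\end{equation}

If $z$ is a standard Gaussian vector and $h$ is $1$-Lipschitz, then (see \cite{BLM})
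\begin{equation}\label{eqconc}
\operatorname{Var}h(z)\le1,\qquad \mathbb P\big(h(z)\ge\E h(z)+s\big)\le e^{-s^2/2}\quad(s\ge0).
\end{equation}
A Gaussian form satisfies $\E(f(x)-f(y))^2=2-2\ip xy^d\le d\|x-y\|^2$ on the sphere. So $\E f_{\max}\le\sqrt{dn}$ by the Sudakov--Fernique inequality. By \eqref{eqconc} and symmetry,
\begin{equation}\label{eqrange}
\max_{x\in\oS^{n-1}}|f(x)|\le2\sqrt{dn}\quad\text{with probability at least }1-2e^{-dn/2}.
\end{equation}
For $R\times R$ matrices $F_i$ and independent standard normal variables $z_i$, we have \cite[Theorem 4.1.1]{Tro}
\begin{equation}\label{eqnck}
\E\Big\|\sum_i z_iF_i\Big\|_{\rm op}\le\sqrt{2\log(2R)}\ \max\Big\{\Big\|\sum_i F_iF_i^T\Big\|_{\rm op},\Big\|\sum_i F_i^TF_i\Big\|_{\rm op}\Big\}^{1/2}.
\end{equation}
The following observation lets us apply \eqref{eqconc} to the bounds $\uf^V$.

\begin{lemma}\label{lemlip}
Let $v$ map a set $K$ to the unit sphere of a Euclidean space, and put $f_z(x)=\ip z{v(x)}$. If $V$ contains $1$ and the coordinates of $v$, then $h(z):=-\underline{f_z}^V$ is finite and $1$-Lipschitz.
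\end{lemma}

\begin{proof}
Clearly $h(z)\ge-f_z(x)$ for each $x\in K$, and $h(0)=0$. For $z\neq0$, the identity
\[
\|z\|+f_z(x)=\tfrac12\|z\|\,\big\|v(x)+z/\|z\|\big\|^2
\]
shows that $h(z)\le\|z\|$. As $\Sigma[V]$ is a convex cone, $h$ is subadditive. Hence $h(z)-h(z')\le h(z-z')\le\|z-z'\|$.
\end{proof}

\section{Size analysis for the unit sphere}\label{secmain}

We first prove a result about matrix-valued functions on the cube. We then derive from it a bound for general Gaussian objective functions, specialize to the sphere, and compare with the Lasserre hierarchy.

\subsection{Square roots with exponential Fourier decay}\label{secroot}

We start with a single variable.

\begin{lemma}\label{lemtwo}
Let $1<p<2$, $\beta\ge1$ and $\rho>0$ satisfy $8\beta^2\rho^2\le p-1$. Let $M,H$ be symmetric matrices with $M\pm H\succeq0$, and define the symmetric matrices $P,Q$ by $P\pm Q=(M\pm\rho H)^{1/2}$. Then
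\[
\Tr(P^2+\beta Q^2)^p\ \le\ \tfrac12\Tr(M+H)^p+\tfrac12\Tr(M-H)^p .
\]
\end{lemma}

\begin{proof}
By continuity we may assume $M\pm H\succ0$. We may also assume that $M$ is diagonal, with entries $m_a>0$. Set
\[
\mathcal E:=\sum_{a,b}H_{ab}^2\max\{m_a,m_b\}^{p-2}.
\]
We show that the number $\Tr M^p+\frac14p(p-1)\mathcal E$ lies between the two sides.

\emph{The right-hand side.} Let $\psi(s)=\Tr(M+sH)^p$ for $|s|\le1$, so that $\psi'(s)=p\Tr(H(M+sH)^{p-1})$. There is a constant $c_p>0$ such that
\[
y^{p-1}=c_p\int_0^\infty\Big(1-\frac u{y+u}\Big)u^{p-2}\,du\qquad(y>0).
\]
Hence $\psi''(s)=p\,\Phi(M+sH)$, where
\[
\Phi(Y):=c_p\int_0^\infty\Tr\big(H(Y+uI)^{-1}H(Y+uI)^{-1}\big)\,u^{p-1}\,du .
\]
The function $\Phi$ is decreasing in the semidefinite order, because inversion is decreasing and $\Tr(HZHZ)$ is increasing in $Z\succeq0$. Since $M+sH\preceq2M$, we get
\[
\psi''(s)\ge p\,\Phi(2M)=p\sum_{a,b}H_{ab}^2\,\frac{(2m_a)^{p-1}-(2m_b)^{p-1}}{2m_a-2m_b}\ge p(p-1)2^{p-2}\mathcal E\ge\tfrac12p(p-1)\mathcal E .
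\]
Here the quotient is read as a derivative when $m_a=m_b$, and it is bounded below by the mean value theorem. Therefore $\frac12(\psi(1)+\psi(-1))\ge\psi(0)+\frac14p(p-1)\mathcal E$.

\emph{The left-hand side.} We have $P^2+Q^2=M$. Thus $Y:=P^2+\beta Q^2$ satisfies $Y-M=(\beta-1)Q^2$ and $Y\preceq\beta M$. The function $Y\mapsto\Tr Y^p$ is convex and $y\mapsto y^{p-1}$ is operator monotone. So
\begin{equation}\label{eqleft}
\Tr Y^p-\Tr M^p\le p(\beta-1)\Tr(Y^{p-1}Q^2)\le p\beta^2\Tr(M^{p-1}Q^2)=p\beta^2\sum_bm_b^{p-1}\|Qe_b\|^2 .
\end{equation}
Let $Z=M\pm\rho H$. From $Me_b=m_be_b$ we obtain
\[
(Z^{1/2}-M^{1/2})e_b=(Z^{1/2}+\sqrt{m_b}\,I)^{-1}(Z-m_bI)e_b=\pm\rho\,(Z^{1/2}+\sqrt{m_b}\,I)^{-1}He_b .
\]
As $\rho\le\frac12$, we have $(Z^{1/2}+\sqrt{m_b}\,I)^2\succeq Z+m_bI\succeq\frac12(M+m_bI)$. It follows that
\[
\|(Z^{1/2}-M^{1/2})e_b\|^2\le2\rho^2\sum_a\frac{H_{ab}^2}{m_a+m_b}.
\]
The vector $Qe_b$ is half the difference of the two vectors $(Z^{1/2}-M^{1/2})e_b$, so it obeys the same bound. Finally, $m_b^{p-1}/(m_a+m_b)\le\max\{m_a,m_b\}^{p-2}$. Hence the last expression in \eqref{eqleft} is at most $2p\beta^2\rho^2\mathcal E\le\frac14p(p-1)\mathcal E$.
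\end{proof}

The lemma does not involve the order of the matrices. This allows an induction in which the order doubles at each step.

\begin{theorem}\label{theoroot}
Let $q>2$, $p=q/(q-1)$, $\beta\ge1$ and $\rho=1/(\beta\sqrt{8q})$. Let $X$ be a function from $\{\pm1\}^N$ to the positive semidefinite $R\times R$ matrices. Then there is a function $A$ on $\{\pm1\}^N$, whose values are matrices with $R$ columns, such that
\[
X(\rho t)=A(t)^TA(t)\qquad\text{for all }t\in\{\pm1\}^N
\]
and, for every $j\geq 0$,
\[
\sum_{|S|=j}\|A_S\|^2\ \le\ \beta^{-j}\Big(R\binom Nj\Big)^{1/q}\big(\E_t\Tr X(t)^p\big)^{1/p}.
\]
\end{theorem}

\begin{proof}
Note that $8\beta^2\rho^2=1/q\le p-1$. For $s\in\{\pm1\}^N$ put
\[
w(s_i)=\binom1{s_i/\sqrt\beta},\qquad U_i(s)=w(s_i)\otimes\cdots\otimes w(s_1)\otimes I_R .
\]
For $i=0,\dots,N$ we construct positive semidefinite matrices $G_i(t_{i+1},\dots,t_N)$ of order $2^iR$ such that, for all signs $s$ and $t$,
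\begin{equation}\label{eqind}
U_i(s)^T\,G_i(t_{i+1},\dots,t_N)\,U_i(s)=X(\rho s_1,\dots,\rho s_i,t_{i+1},\dots,t_N),
\end{equation}
and such that $\E\Tr G_i^p\le\E\Tr X^p$. We take $G_0=X$.

Suppose $G_{i-1}$ is given. Fix $t_{i+1},\dots,t_N$ and write $G_{i-1}=M+t_iH$. With $P,Q$ as in Lemma \ref{lemtwo}, define
\[
G_i(t_{i+1},\dots,t_N):=\begin{pmatrix}P\\ \sqrt\beta\,Q\end{pmatrix}\begin{pmatrix}P&\sqrt\beta\,Q\end{pmatrix}.
\]
This matrix has the same nonzero eigenvalues as $P^2+\beta Q^2$. So Lemma \ref{lemtwo} gives $\E\Tr G_i^p\le\E\Tr G_{i-1}^p$. Moreover,
\[
(w(s_i)\otimes I)^T\,G_i\,(w(s_i)\otimes I)=(P+s_iQ)^2=M+\rho s_iH .
\]
Both sides of \eqref{eqind} for the index $i-1$ are affine in $t_i$, so that identity also holds at $t_i=\rho s_i$. Since $U_i(s)=(w(s_i)\otimes I)U_{i-1}(s)$, this proves \eqref{eqind} for the index $i$.

The matrix $G_N$ is constant, and we set $A(s):=G_N^{1/2}U_N(s)$. Then $A(s)^TA(s)=X(\rho s)$. Index the $2^N$ blocks of columns of $G_N^{1/2}$ by the subsets $S\subseteq[N]$. The coefficient $A_S$ is $\beta^{-|S|/2}$ times block $S$. Therefore $\sum_{|S|=j}\|A_S\|^2=\beta^{-j}\Tr(G_NJ)$, where $J$ is a coordinate projection of rank $R\binom Nj$. H\"older's inequality $\Tr(G_NJ)\le(\Tr G_N^p)^{1/p}(\Tr J)^{1/q}$ completes the proof.
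\end{proof}

\subsection{The bound for arbitrary relaxations}\label{seclower}

In this subsection, $\Omega$ is a finite set and $v$ maps $\Omega$ to the unit sphere of a Euclidean space $\mathcal W$. We put $f_z(x)=\ip z{v(x)}$ for $z\in\mathcal W$, and $x,y$ denote independent uniform elements of $\Omega$.

\begin{theorem}\label{theogen}
There is an absolute constant $c_0>0$ with the following property. Let $D,N\ge1$ be integers such that
\begin{equation}\label{eqld}
\sum_{j=0}^{2D}\binom Nj\,\E_{x,y}|\ip{v(x)}{v(y)}|^j\ \le\ 2 .
\end{equation}
Let $V$ be a space of functions on $\Omega$ that contains $1$ and the coordinates of $v$, with $\dim V\le e^D$. Put $h(z)=-\underline{f_z}^V$ and $q=3+\log(1+N/D)$. Then, for a standard Gaussian vector $z\in\mathcal W$,
\[
\E\,h(z)\ \ge\ c_0\sqrt{N/q}-1 .
\]
\end{theorem}

Condition \eqref{eqld} is a variant of the low-degree criterion used to predict computational hardness \cite{H17,KWB}. The kernel $\kappa_x$ in the proof is an instance of pseudo-calibration \cite{B19}.

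\begin{proof}
Let $R=\dim V$. Let $\phi=(\phi_1,\dots,\phi_R)^T$ be an orthonormal basis of $V$ for the uniform probability measure on $\Omega$. The elements of $\Sigma[V]$ are the functions $\phi^TX\phi$ with $X\succeq0$, and such a function has mean $\Tr X$. In particular $\Sigma[V]$ is closed. So for each $z$ there is $X_z\succeq0$ with
\begin{equation}\label{eqcert}
h(z)+f_z(x)=\phi(x)^TX_z\,\phi(x)\qquad(x\in\Omega).
\end{equation}
Since $f_z\le h(-z)$ on $\Omega$, averaging gives $\Tr X_z\le h(z)+h(-z)$.

Let $\Omega'=\{x:\|\phi(x)\|^2\le2R\}$. As $\E_x\|\phi(x)\|^2=R$, we have $|\Omega'|\ge|\Omega|/2$. We write $\E'$ for averages over $\Omega'$. In Steps 1 and 2, we fix arbitrary vectors $z_1,\dots,z_N\in\mathcal W$.

\smallskip
\emph{Step 1: passing to squares of low degree.} For $t\in\{\pm1\}^N$ set
\[
z(t)=\frac1{\sqrt N}\sum_{i=1}^Nt_iz_i,\qquad g(t)=h(z(t)),\qquad X(t)=X_{z(t)},
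\]
and let $m=\|g\|_2$. Then $\Tr X(t)\le g(t)+g(-t)$, and so $\|\Tr X\|_2\le2m$. Apply Theorem \ref{theoroot} with the given $q$ and with $\beta=e^{10}$, and let $\rho$ and $A$ be as in that theorem. Take \eqref{eqcert} at $z=z(t)$, extend both sides multilinearly, and evaluate at $\rho t$. Since $f_{z(t)}$ is linear in $t$, this gives
\begin{equation}\label{eqsmooth}
g(\rho t)+\rho f_{z(t)}(x)=\|A(t)\phi(x)\|^2\qquad(t\in\{\pm1\}^N,\ x\in\Omega).
\end{equation}

Let $B=\sum_{|S|\le D}A_St^S$. We have $(\E\Tr X^p)^{1/p}\le\|\Tr X\|_2\le2m$. For $j>D$ we also have $R^{1/q}\le e^j$ and $\binom Nj\le(eN/D)^j\le e^{qj}$. Hence
\[
\|A-B\|_2^2\le2m\sum_{j>D}e^{-8j}\le m\,e^{-8D}.
\]
Next, $\|A(t)\|^2=\Tr X(\rho t)$, and replacing $t$ by $\rho t$ does not increase the $2$-norm. So $\|A\|_2^2\le\|A\|_4^2\le2m$. By \eqref{eqbonami}, $\|B\|_4\le3^{D/2}\sqrt{2m}$. Put
\[
\Delta:=A^TA-B^TB=A^T(A-B)+(A-B)^TB .
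\]
H\"older's inequality gives
\begin{equation}\label{eqdelta}
\|\Delta\|_{4/3}\le(\|A\|_4+\|B\|_4)\,\|A-B\|_2\le2\sqrt2\cdot3^{D/2}e^{-4D}\,m .
\end{equation}

\smallskip
\emph{Step 2: evaluating at unfavourable signs.} For $x\in\Omega$ choose $u(x)\in\{\pm1\}^N$ such that $u_i(x)f_{z_i}(x)=-|f_{z_i}(x)|$ for all $i$. Define
\[
\kappa_x(t)=\sum_{|S|\le2D}u(x)^St^S,\qquad \zeta(t)=\E'_x\,\kappa_x(t),\qquad Z(t)=\E'_x\,\kappa_x(t)\phi(x)\phi(x)^T .
\]
Every function $F$ of degree at most $2D$ satisfies $\E_t\,\kappa_x(t)F(t)=F(u(x))$. This applies to $F(t)=f_{z(t)}(x)$ and to $F(t)=\|B(t)\phi(x)\|^2$. Multiply \eqref{eqsmooth} by $\kappa_x(t)$, and average over $t$ and over $x\in\Omega'$. We obtain
\[
\E_t\,\zeta(t)g(\rho t)-\frac\rho{\sqrt N}\,\E'_x\sum_{i=1}^N|f_{z_i}(x)|=\E'_x\|B(u(x))\phi(x)\|^2+\E_t\Tr\big(Z(t)\Delta(t)\big).
\]
The first term on the left is at most $m\|\zeta\|_2$. The first term on the right is nonnegative. The function $Z$ has degree at most $2D$. So by \eqref{eqbonami} and \eqref{eqdelta}, the absolute value of the last term is at most
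\[
\|Z\|_4\|\Delta\|_{4/3}\le2\sqrt2\cdot3^{3D/2}e^{-4D}\,m\|Z\|_2\le e^{-D}m\|Z\|_2\le m\|Z\|_2/R .
\]
Consequently
\begin{equation}\label{eqkey}
\frac\rho{\sqrt N}\,\E'_x\sum_{i=1}^N|f_{z_i}(x)|\ \le\ m\,\big(\|\zeta\|_2+\|Z\|_2/R\big).
\end{equation}
This inequality no longer involves the choices of $X$ and $A$.

\smallskip
\emph{Step 3: averaging.} Now let $z_1,\dots,z_N$ be independent standard Gaussian vectors. Note that $\phi$ and $\Omega'$ do not depend on them. Each $z(t)$ is standard Gaussian, so $\E\,m^2=\E\,h(z)^2$. The left-hand side of \eqref{eqkey} has expectation $\rho\sqrt{2N/\pi}$. By Sheppard's formula,
\[
\theta(x,y):=\E\,u_i(x)u_i(y)=\tfrac2\pi\arcsin\ip{v(x)}{v(y)},\qquad\text{so}\quad|\theta(x,y)|\le|\ip{v(x)}{v(y)}| .
\]
By independence, $\E\,\E_t\,\kappa_x(t)\kappa_y(t)=\sum_{j\le2D}\binom Nj\theta(x,y)^j$. Using \eqref{eqld} and $|\Omega'|\ge|\Omega|/2$, we find
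\begin{align*}
\E\|\zeta\|_2^2&=\E'_{x,y}\sum_{j\le2D}\binom Nj\theta(x,y)^j\le8,\\
\E\|Z\|_2^2&=\E'_{x,y}\,\ip{\phi(x)}{\phi(y)}^2\sum_{j\le2D}\binom Nj\theta(x,y)^j\le32R^2 .
\end{align*}
Take expectations in \eqref{eqkey} and apply the Cauchy--Schwarz inequality. This yields
\[
\rho\sqrt{2N/\pi}\le9\,(\E\,h(z)^2)^{1/2},\qquad\text{where }\rho=e^{-10}/\sqrt{8q}.
\]
Finally, $\E\,h(z)\ge0$, since $h(z)\ge-f_z(x)$ for any fixed $x$. Also $\operatorname{Var}h(z)\le1$, by Lemma \ref{lemlip} and \eqref{eqconc}. Thus $(\E\,h(z)^2)^{1/2}\le\E\,h(z)+1$, and the theorem follows.
\end{proof}

It remains to choose $D$ and $N$.

\begin{theorem}\label{theoV}
Let $n$ be large enough in terms of $d$, and let $\log n\le k\le n$. Assume that $\dim\mathcal W\le n^d$ and
\begin{equation}\label{eqmom}
\E_{x,y}|\ip{v(x)}{v(y)}|^j\le(dj/n)^{dj/2}\qquad\text{for all integers }j\ge1 .
\end{equation}
Let $V$ be any space of functions on $\Omega$ with $\dim V\le e^{3k}$. Then a standard Gaussian $z\in\mathcal W$ satisfies
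\[
\underline{f_z}^V\le-\,c\,\frac{\Gamma(n,k)}{\sqrt{\log(en/k)}}\qquad\text{with probability at least }1-e^{-cn}.
\]
\end{theorem}

\begin{proof}
Add $1$ and the coordinates of $v$ to $V$. This can only increase the bound, and the new space has dimension at most $e^{3k}+1+n^d\le e^{(d+2)k}$. Set
\[
D=\lceil(d+2)k\rceil,\qquad N=\Big\lfloor\frac De\Big(\frac n{2dD}\Big)^{d/2}\Big\rfloor .
\]
The number inside the floor is of order $k(n/k)^{d/2}=\Gamma(n,k)^2\ge n$. For large $n$ we therefore have $N\ge1$ and $N\ge c\,\Gamma(n,k)^2$. For $1\le j\le2D$, assumption \eqref{eqmom} gives
\[
\binom Nj\E_{x,y}|\ip{v(x)}{v(y)}|^j\le\Big[\frac{eN}j\Big(\frac{dj}n\Big)^{d/2}\Big]^j\le\Big[\frac{eN}{2D}\Big(\frac{2dD}n\Big)^{d/2}\Big]^j\le2^{-j}.
\]
So \eqref{eqld} holds, and Theorem \ref{theogen} applies with $q\le C\log(en/k)$. Since $d\ge3$,
\[
\frac Nq\ \ge\ c\,\frac{\Gamma(n,k)^2}{\log(en/k)}\qquad\text{and}\qquad\frac{\Gamma(n,k)^2}{\log(en/k)}\ \ge\ n\,\frac{\sqrt{n/k}}{\log(en/k)}\ \ge\ \frac n2 .
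\]
By Lemma \ref{lemlip} and \eqref{eqconc}, applied to $-h$, we have $h(z)\ge\frac12c_0\sqrt{N/q}-1$ with probability at least $1-\exp(-c_0^2N/(8q))$. For large $n$ this is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theomain}(i)]
Take $\Omega=\{\pm n^{-1/2}\}^n\subseteq\oS^{n-1}$ and $v(x)=x^{\otimes d}$. Then $\ip{v(x)}{v(y)}=\ip xy^d$, so \eqref{eqmom} follows from \eqref{eqkh}. Lemma \ref{lemV}(a) gives a space $V$ of dimension at most $e^{2k}+1\le e^{3k}$ with $\sdp(f)\le\uf^V$ for all $f$. Restrict $V$ to $\Omega$ and apply Theorem \ref{theoV}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corworst}]
Let $k=\max\{\log R,\log n\}$. We may assume $k\le n$, and we put $\xi=n/k$. For large $n$, some form $f$ satisfies both the inequality in Theorem \ref{theomain}(i) and the one in \eqref{eqrange}. By hypothesis, $\sdp(f)\ge-(2+4\alpha)\sqrt{dn}$. Hence
\begin{equation}\label{eqxi}
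\xi^{(d-2)/2}\le C\alpha^2\log(e\xi).
\end{equation}
As $\log(e\xi)\le4\xi^{1/4}$, this gives $\xi^{1/4}\le C\alpha^2$, and so $\log(e\xi)\le C\log\alpha$. Substituting this into \eqref{eqxi} gives $\xi\le C(\alpha^2\log\alpha)^{2/(d-2)}$.
\end{proof}

\subsection{The analysis is nearly tight for the Lasserre hierarchy}\label{sectight}

To prove Theorem \ref{theomain}(ii) we represent $f$ by a matrix acting on symmetric tensors, as in \cite{DW}. We bound its norm using \eqref{eqnck}, as in the spectral methods of \cite{Has,WAM}.

Let $a=\lfloor d/2\rfloor$ and $s=\lfloor r/2\rfloor$, so that $s\ge2a$. Let $\Pi_s$ be the orthogonal projection of $(\oR^n)^{\otimes s}$ onto the space of symmetric tensors, which has dimension $R_s=\binom{n+s-1}s$. For $I,J\in[n]^a$ define the following operators on this space:
\[
E_{IJ}=\Pi_s\,(e_Ie_J^T\otimes\mathrm{Id})\,\Pi_s,\qquad F_{IJ}=\tfrac12(E_{IJ}+E_{IJ}^T).
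\]
On the sphere we have $\ip{x^{\otimes s}}{F_{IJ}x^{\otimes s}}=x^Ix^J$, where $x^I=x_{i_1}\cdots x_{i_a}$.

\begin{lemma}\label{lemvar}
We have $\sum_{I,J}F_{IJ}^2\preceq\sigma^2\,\mathrm{Id}$, where $\sigma^2:=R_s/R_{s-a}\le C(n/r)^a$.
\end{lemma}

\begin{proof}
Let $\pi_i$ exchange the tensor factors $1$ and $i$. Then $\Pi_s=\frac1s(\mathrm{Id}+\sum_{i\ge2}\pi_i)(\mathrm{Id}\otimes\Pi_{s-1})$. So the partial trace of $\Pi_s$ over the first factor is $\frac{n+s-1}s\Pi_{s-1}$. Iterating, its partial trace over the first $a$ factors is $\sigma^2\Pi_{s-a}$, where $\sigma^2$ is a product of $a$ numbers, each at most $2(n+s)/s$. Hence
\[
\sum_{I,J}E_{IJ}E_{IJ}^T=\Pi_s(\mathrm{Id}\otimes\sigma^2\Pi_{s-a})\Pi_s=\sigma^2\Pi_s .
\]
The claim follows from $E_{IJ}^T=E_{JI}$ and $F_{IJ}^2\preceq\frac12(E_{IJ}E_{IJ}^T+E_{IJ}^TE_{IJ})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theomain}(ii)]
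By Lemma \ref{lemlip} and \eqref{eqconc}, and because $\Gamma(n,r)\ge\sqrt n$, it suffices to bound the expectation of $-\uf^{(r)}$. Put $L=2\log(2R_s^2)$. Then $L\le Cr\log(en/r)$, and in particular $L\le Cn$.

Let $d=2a$. On the sphere, $f(x)=\ip{x^{\otimes s}}{Kx^{\otimes s}}$ with $K=\sum_{I,J}z_{IJ}F_{IJ}$. Since $\|K\|_{\rm op}\mathrm{Id}+K\succeq0$, we have $-\uf^{(r)}\le\|K\|_{\rm op}$. By \eqref{eqnck} and Lemma \ref{lemvar},
\[
\E\|K\|_{\rm op}\le\sigma\sqrt L\le C\,\Gamma(n,r)\sqrt{\log(en/r)} .
\]

Now let $d=2a+1$. Write $f=\sum_{i=1}^nx_if_i$, where the $f_i$ are independent Gaussian forms of degree $2a$, with matrices $K_i$ as above. Let $T=\sum_i(K_i\otimes K_i-\E\,K_i\otimes K_i)$ and $\gamma=(n+\|T\|_{\rm op})^{1/2}$. On the sphere, $\sum_if_i(x)^2=n+\ip{x^{\otimes2s}}{Tx^{\otimes2s}}$, and hence
\[
2\gamma(\gamma+f)=\sum_i(\gamma x_i+f_i)^2+\ip{x^{\otimes2s}}{(\|T\|_{\rm op}\mathrm{Id}-T)\,x^{\otimes2s}} .
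\]
Thus $-\uf^{(r)}\le\gamma$.

If $b$ is a bilinear map into a normed space and $z,z'$ are independent standard Gaussian vectors, then
\[
\E\|b(z,z)-\E\,b(z,z)\|\le\E\|b(z,z)-b(z',z')\|\le2\,\E\|b(z,z')\| .
\]
The second inequality follows on replacing $z,z'$ by $(z\pm z')/\sqrt2$. We apply this to $\sum_iK_i\otimes K_i'$ and to $\sum_iK_iK_i'$, where the $K_i'$ are independent copies of the $K_i$. Let $\Lambda=\|\sum_iK_i^2\|_{\rm op}$. Conditionally on the $K_i$, both sums are Gaussian series, and for both the maximum in \eqref{eqnck} is at most $\sigma^2\Lambda$. Therefore
\[
\E\|T\|_{\rm op}\le2\sigma\sqrt{L\,\E\Lambda},\qquad \E\Lambda\le n\sigma^2+2\sigma\sqrt{L\,\E\Lambda}.
\]
The second inequality gives $\sqrt{\E\Lambda}\le\sigma(\sqrt n+2\sqrt L)\le C\sigma\sqrt n$. The first then gives
\[
\E\gamma^2\le n+C\sigma^2\sqrt{nL}\le C\,\Gamma(n,r)^2\sqrt{\log(en/r)} .\qedhere
\]
\end{proof}

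\section{Implications for upper bounds, nonnegative forms and separable states}\label{secimpl}

In this section $n$ is assumed to be large enough. De Klerk and Laurent \cite{dKL} asked how the upper bounds \eqref{equp} behave for more general reference measures. Our first application shows that no measure avoids exponential size. In fact it applies to all spectrahedral shadows, whether they bound $f_{\min}$ from above, from below, or neither.

\begin{corollary}\label{corupper}
Fix $0\le\varepsilon<1/2$. Let $\mathcal K$ be a spectrahedral shadow of size $R$ consisting of linear functionals on the forms of degree $d$. If
\[
\Big|\inf_{\ell\in\mathcal K}\ell(f)-f_{\min}\Big|\le\varepsilon\,(f_{\max}-f_{\min})\qquad\text{for all }f,
\]
then $R=2^{\Omega(n)}$. In particular, whatever the reference measure, the guarantee $\of^{(r)}-f_{\min}\le\varepsilon(f_{\max}-f_{\min})$ for all forms of degree $d$ requires $r=\Omega(n)$.
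\end{corollary}

\begin{proof}
Let $\mathcal M$ be the convex hull of the evaluations at points of the sphere. The set $\mathcal B=\mathcal M-\mathcal M$ has support function $f\mapsto f_{\max}-f_{\min}$. The set $\mathcal C=\mathcal K-\mathcal K$ is a spectrahedral shadow of size $2R$. Applying the hypothesis to $f$ and $-f$ gives $(1-2\varepsilon)\mathcal B\subseteq\operatorname{cl}\mathcal C\subseteq2\mathcal B$. A convex set contains the relative interior of its closure, so $\mathcal B\subseteq\tau\mathcal C$ for $\tau=2/(1-2\varepsilon)$.

Fix $\ell_0\in\mathcal M$. Then $\mathcal M\subseteq\ell_0+\tau\mathcal C\subseteq\ell_0+2\tau\mathcal B$. Hence $\ell_0+\tau\mathcal C$ defines a relaxation of size $2R$ to which Corollary \ref{corworst} applies, with $\alpha=2\tau$. For the last claim, the functionals $f\mapsto\int fs\,d\mu$ in \eqref{equp} form a spectrahedral shadow of size $\binom{n+r}r$. This size is $e^{o(n)}$ when $r=o(n)$.
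\end{proof}

Next let $d\ge4$ be even. Scheiderer \cite{Sch} showed that, outside Hilbert's cases, the cone of nonnegative forms is not a spectrahedral shadow. We can now show that shadows of subexponential size do not even approximate it from the inside. By \eqref{eqrange}, the form $f+2\sqrt{dn}\,\|x\|^d$ is nonnegative with high probability when $f$ is Gaussian.

\begin{corollary}\label{corcone}
Let $\log n\le k\le n$, and let $\mathcal C$ be a spectrahedral shadow of size at most $e^k$ consisting of nonnegative forms of degree $d$. With probability at least $1-e^{-cn}$, a Gaussian form $f$ satisfies
\[
f+\lambda\|x\|^d\notin\mathcal C\qquad\text{for all }\lambda<c\,\Gamma(n,k)/\sqrt{\log(en/k)} .
\]
\end{corollary}

\begin{proof}
Repeat the proof of Theorem \ref{theomain}(i), with Lemma \ref{lemV}(b) in place of Lemma \ref{lemV}(a).
\end{proof}

Finally, a main motivation of \cite{DW,FF} is the set of separable quantum states,
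\[
\Sep_n=\operatorname{conv}\{uu^*\otimes ww^*:\ u,w\in\mathbb C^n,\ \|u\|=\|w\|=1\}.
\]
It is not a spectrahedral shadow for $n\ge3$ \cite{Faw}. Approximating it within a constant factor by positive-map criteria takes exponentially many maps \cite{AS}. The following bound allows arbitrary auxiliary variables.

\begin{corollary}\label{corsep}
Let $\alpha\ge2$ and $\omega=\mathrm{Id}/n^2$. If a spectrahedral shadow $\mathcal K$ of size $R$ satisfies
\[
\Sep_n\subseteq\mathcal K\subseteq\omega+\alpha(\Sep_n-\omega),
\]
then $\max\{\log R,\log n\}\ge c\,n/(\alpha^2\log\alpha)$, for an absolute constant $c>0$.
\end{corollary}

\begin{proof}
Let $\mathcal W$ be the real space of Hermitian $n^2\times n^2$ matrices, with the trace inner product. It has dimension $n^4$. Let $\Omega$ consist of the pairs $(x,x')$ of points in $\{\pm n^{-1/2}\}^n$, and put $v(x,x')=xx^T\otimes x'x'^T\in\Sep_n$. By \eqref{eqkh}, the $j$th moment in \eqref{eqmom} is at most $(2j/n)^{2j}$. So \eqref{eqmom} holds with $d=4$.

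Let $k=\max\{\log R,\log n\}$. We may assume $k\le n$. Let $z\in\mathcal W$ be standard Gaussian. By Lemma \ref{lemV}(a) and Theorem \ref{theoV}, with high probability
\[
\inf_{Y\in\math K}\ip zY\le-c\,\frac{\sqrt n\,\sqrt{n/k}}{\sqrt{\log(en/k)}} .
\]
On the other hand, for unit vectors we have
\[
\|uu^*\otimes ww^*-u'u'^*\otimes w'w'^*\|^2\le8\big(\|u-u'\|^2+\|w-w'\|^2\big).
\]
The Sudakov--Fernique inequality therefore gives $\E\max_{Y\in\Sep_n}\ip zY\le8\sqrt n$. So with high probability $|\ip zY|\le9\sqrt n$ on $\Sep_n$, and thus $|\ip zY|\le18\alpha\sqrt n$ on $\mathcal K$. Comparing the two estimates gives \eqref{eqxi} with $d=4$ and $\xi=n/k$, and we conclude as before.
\end{proof}

\section{Concluding remarks}

We have shown that every semidefinite relaxation needs exponential size to reach a constant relative error on the sphere, and that on Gaussian forms the Lasserre hierarchy is close to best possible at every smaller size. These statements are unconditional, but they concern relaxations whose feasible region is independent of the objective. They do not show that approximating \eqref{eqfmin} is NP-hard. Also, Corollary \ref{corsep} is about multiplicative approximation. It gives no bound for approximating $\Sep_n$ within constant trace distance.

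A gap that is polylogarithmic in $n/k$ remains between the two parts of Theorem \ref{theomain}. In the lower bound, the factor $\sqrt{\log(en/k)}$ comes from the term $\binom Nj^{1/q}$ in Theorem \ref{theoroot}. It would be interesting to know whether that theorem has a version that does not depend on $N$. We have not tried to optimize the constants, and we do not claim that Gaussian forms are the worst inputs for the Lasserre hierarchy.

Theorem \ref{theogen} uses no property of the sphere other than the moments in \eqref{eqld}. For any feasible set and any Gaussian objective of constant variance, it turns a computation of these moments into a size bound for all semidefinite relaxations.

\end{document}
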